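\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\real}{{\bf R}}
\renewcommand{\d}{\,{\rm d}}
\renewcommand{\Re}{{\rm Re\,}}
\renewcommand{\div}{\mathop{\rm div}\nolimits}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}
\newcommand{\uu}{{\bf u}}
\newcommand{\UU}{{\bf U}}
\newcommand{\FF}{{\bf F}}
\newcommand{\ee}{{\bf e}}
\newcommand{\OO}{{\boldsymbol\Omega}}
\newcommand{\oo}{{\boldsymbol\omega}}
\newcommand{\LLL}{{\mathbb L}}
\newcommand{\PPP}{{\mathbb P}}
\newcommand{\DDD}{{\mathbb D}}
\newcommand{\HHH}{{\mathbb H}}
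\newcommand{\XXX}{{\mathbb X}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\proof}{{\noindent\bf Proof:\ }}
\newcommand{\QED}{\mbox{}\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Three-Dimensional Stability and Non-Uniqueness\\ of Asymmetric Burgers Vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Burgers vortices of the three-dimensional Navier-Stokes
equation with asymmetry parameter $\lambda\in[0,1)$ and circulation
Reynolds number $|\alpha|$. We prove that such a vortex is asymptotically
stable with respect to three-dimensional perturbations whenever it is
linearly stable with respect to two-dimensional ones. We then construct
stable vortices in two regimes: nearly round ones for
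$|\alpha|\ge C\log\frac2{1-\lambda}$, and flat ones for
$|\alpha|\le c(1-\lambda)^{-1/2}$. It follows that a stable vortex exists
for all $(\lambda,\alpha)$ outside a compact subset of
$(0,1)\times(\real\setminus\{0\})$. The two regimes overlap when $\lambda$
is close to one. There the expected uniqueness and stability of Burgers
vortices both fail: two stable vortices coexist with a third one which is
not asymptotically stable.
\end{abstract}

\section{Introduction}\label{intro}

A vortex tube in a turbulent flow persists because stretching by the
surrounding fluid compensates for viscous diffusion. The explicit solution
of Burgers \cite{Bu} describes this balance in an axisymmetric strain.
Since real strains are not axisymmetric, one is led to a family of problems
with two parameters, the asymmetry $\lambda\in[0,1)$ of the strain and the
circulation $\alpha$ of the vortex. Asymmetric vortices were first studied
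by formal expansions and numerical computations \cite{RS,MKO,PP}. Gallay
and Wayne proved that they exist if $|\alpha|$ is small \cite{GW06} or if
$\lambda$ is small \cite{GW07}. Maekawa \cite{Ma1,Ma2} obtained existence
for all parameters, and described the limit $|\alpha|\to\infty$ at fixed
$\lambda$.

Less is known about stability. For two-dimensional perturbations it was
proved for $\lambda=0$ in \cite{GW05}, for small $\lambda$ in \cite{GW07},
and for $\lambda<1/2$ and large $|\alpha|$ in \cite{Ma1}; see
\cite[Section~4]{GM16} for a review. For three-dimensional perturbations,
Gallay and Wayne \cite{GW06} treated the case where $|\alpha|$ is small,
depending on $\lambda$. Gallay and Maekawa \cite{GM11} treated $\lambda=0$
and all $\alpha$. They noted that their result extends to $\lambda$ small,
depending on $\alpha$, and left the general asymmetric case open. No
instability was found numerically \cite{PP}, and the expectation expressed
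in \cite[Section~1]{GM16} is that the uniqueness and stability properties of
the axisymmetric vortex carry over to the asymmetric case.

In this paper we prove that vortices which are stable in three dimensions
exist for all parameters outside a compact set. In particular they exist
for every $\lambda$ if $|\alpha|$ is large, and for every $\alpha$ if
$\lambda$ is close to $0$ or to $1$. We also show that the expectation
above is false.

\medskip
We use units in which the viscosity and the axial rate of strain are equal
to one. The straining flow is
\[
  \uu^s(x)=(-ax_1,-\epsilon x_2,x_3)~,\qquad
  a=\frac{1+\lambda}2~,\qquad \epsilon=\frac{1-\lambda}2~.
\]
If the velocity is $\uu^s+\UU$, the vorticity $\OO=\nabla\times\UU$
satisfies
\begin{equation}\label{3DV}
  \partial_t\OO=\Delta\OO-(\uu^s\cdot\nabla)\OO+(\OO\cdot\nabla)\uu^s
  +\nabla\times(\UU\times\OO)~,\qquad \nabla\cdot\OO=0~,
\end{equation}
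and $\UU$ is recovered from $\OO$ by the Biot-Savart law. For
$\OO=\Omega(x_1,x_2,t)\ee_3$ this reduces to
\begin{equation}\label{2DV}
  \partial_t\Omega+\cB(\Omega,\Omega)=L\Omega~,\qquad
  Lf=\Delta f+\div(Ax\,f)~,\qquad \cB(f,g)=\div\bigl((K*f)g\bigr)~,
\end{equation}
where $x\in\real^2$, $A={\rm diag}(a,\epsilon)$,
$K(x)=x^\perp/(2\pi|x|^2)$ and $x^\perp=(-x_2,x_1)$. The kernel of $L$
contains the Gaussian
$G_\lambda=(2\pi)^{-1}\sqrt{a\epsilon}\,e^{-Ax\cdot x/2}$, and we write
$G=G_0$.

A {\em Burgers vortex} with parameters $(\lambda,\alpha)$ is a stationary
solution $\Omega$ of \eqref{2DV} in the Schwartz space $\cS=\cS(\real^2)$
such that $\int\Omega\d x=\alpha$. The linearization of \eqref{2DV} at
$\Omega$ is
\[
  \cL w=Lw-\cB(\Omega,w)-\cB(w,\Omega)~.
\]
By an eigenvalue of $\cL$ we always mean one with an eigenfunction of zero
mean in the complexified space $\cS$. The {\em gap} of $\Omega$ is
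\[
  \nu(\Omega)=-\sup\{\Re\zeta\,|\,\zeta\hbox{ is an eigenvalue of }\cL\}~.
\]
We have $\nu(\Omega)\le\epsilon$, because
$\cL\partial_2\Omega=-\epsilon\partial_2\Omega$ (if $\Omega=0$, use
$\partial_2G_\lambda$ instead). We call $\Omega$ {\em stable} if
$\nu(\Omega)>0$.

Perturbations are measured in the spaces of \cite{GW06}. Let
$b=(1+x_1^2)^{1/2}(1+x_2^2)^{1/2}$, and let $L^p(m)$ be the space of
functions on $\real^2$ with finite norm $\|b^mf\|_{L^p}$. Let $L^2_0(m)$ be
the subspace of $L^2(m)$ of functions with zero mean, and let
$X^p(m)=C^0_b(\real,L^p(m))$, where the first variable is $x_3$. We write
$x_\perp=(x_1,x_2)$, and we fix $m>3/2$ throughout. Solutions of
\eqref{3DV} are mild solutions which are locally bounded in time with values
in $X^2(m)$, and continuous in time locally uniformly in $x_3$.

Our first result justifies the word ``stable''.

\begin{theorem}\label{thm3D}
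Let $\Omega$ be a Burgers vortex with parameters $(\lambda,\alpha)$, and
assume that $0<\mu<\nu(\Omega)$. There exist $\delta,C>0$ with the following
property. If $\oo^0\in X^2(m)^3$ is divergence-free and
$\|\oo^0\|_{X^2(m)}\le\delta$, then
$\alpha'=\alpha+\int\omega^0_3\d x_\perp$ does not depend on $x_3$, and
there is a Burgers vortex $\Omega'$ with parameters $(\lambda,\alpha')$ such
that $\|\Omega'-\Omega\|_{L^2(m)}\le C|\alpha'-\alpha|$. The solution of
\eqref{3DV} with initial data $\Omega\ee_3+\oo^0$ is global, and
\begin{equation}\label{conv}
  \|\OO(t)-\Omega'\ee_3\|_{X^2(m)}\le Ce^{-\mu t}\|\oo^0\|_{X^2(m)}~,
  \qquad t\ge0~.
\end{equation}
\end{theorem}

\begin{remark}
The criterion is sharp. Differentiating \eqref{conv} with respect to
two-dimensional initial data shows that it cannot hold with
$\mu>\nu(\Omega)$. The circulation is allowed to vary with $x_3$ in
\cite{GW06}, but this cannot happen for a divergence-free field, as was
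observed in \cite{GM11}. This is why the convergence in \eqref{conv} is
uniform in $x_3$.
\end{remark}

The second result provides stable vortices.

\begin{theorem}\label{thmexist}
There exist absolute constants $c_*,C_*>0$ such that the following holds.\\[1mm]
i) If $\lambda\in[0,1)$ and $|\alpha|\ge C_*\log(1/\epsilon)$, there is a
stable Burgers vortex $\Omega^\circ$ with
$\|\Omega^\circ-\alpha G\|_{L^1}\le C_*$. If moreover
$|\alpha|\ge C_*/\epsilon$, then $\nu(\Omega^\circ)=\epsilon$.\\[1mm]
ii) If $\lambda\in[1/2,1)$ and $|\alpha|\le c_*\epsilon^{-1/2}$, there is a
stable Burgers vortex $\Omega^\flat$ with $\nu(\Omega^\flat)=\epsilon$ and
$\sup_{x_2}\int|\Omega^\flat|\d x_1\le C_*|\alpha|\sqrt\epsilon$.\\[1mm]
iii) There is a compact set $\cK\subset(0,1)\times(\real\setminus\{0\})$
such that a stable Burgers vortex exists for every
$(\lambda,\alpha)\in([0,1)\times\real)\setminus\cK$.
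\end{theorem}

We call $\Omega^\circ$ the {\em round} vortex and $\Omega^\flat$ the
{\em flat} vortex. When $\lambda$ is close to one, their domains of
existence overlap.

\begin{theorem}\label{thmthree}
There exists $\lambda_*<1$ such that, if $\lambda\in[\lambda_*,1)$, the
range
\begin{equation}\label{window}
  C_*\log(1/\epsilon)\le|\alpha|\le c_*\epsilon^{-1/2}
\end{equation}
is nonempty, and for each $\alpha$ in this range there are at least three
Burgers vortices with parameters $(\lambda,\alpha)$. The stable vortices
$\Omega^\circ$ and $\Omega^\flat$ are two of them. A third one is not
asymptotically stable, even for two-dimensional perturbations in
$L^2_0(m)$, and its linearization $\cL$ has a real eigenvalue $\zeta\ge0$.
\end{theorem}

The heuristic picture is the following. The flat vortex is a layer of length
$\epsilon^{-1/2}$, and strained layers are stable when their circulation per
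unit length is small \cite{Neu,BK}. A round vortex leaks circulation at a
rate which is exponentially small in $|\alpha|$ \cite{MKO,PP}. The weak
strain $\epsilon$ can make up for this loss as soon as
$|\alpha|\gg\log(1/\epsilon)$.

\begin{remark}
The range of $\alpha$ in Theorem~\ref{thmexist}~ii) is optimal up to the
value of $c_*$, see Remark~\ref{sharp}. Three questions are left open. We do
not know whether a stable vortex exists when $(\lambda,\alpha)\in\cK$. We do
not prove that the logarithmic threshold is optimal. We do not exclude that
$\zeta=0$ in Theorem~\ref{thmthree}.
\end{remark}

Section~\ref{exist} is two-dimensional and contains the proofs of
Theorems~\ref{thmexist} and \ref{thmthree}. Theorem~\ref{thm3D} is proved in
Section~\ref{stab}. The appendix recalls the estimates that we take from
\cite{GW06} and establishes three auxiliary lemmas.

\section{Existence of stable Burgers vortices}\label{exist}

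In this section $x\in\real^2$, $r=|x|$ and $\jx=(1+r^2)^{1/2}$. The symmetry
$\Omega(x)\mapsto-\Omega(x_1,-x_2)$ allows us to assume that $\alpha\ge0$.
Given a Burgers vortex $\Omega$, we set
\[
  U=K*\Omega~,\qquad V=U-Ax~,\qquad \cA=\Delta+V\cdot\nabla~,\qquad
  \cA^*=\Delta-\div(V\,\cdot\,)=L-U\cdot\nabla~.
\]
Thus $\div V=-1$, $\cA^*\Omega=0$ and
$\cL w=\cA^*w-(K*w)\cdot\nabla\Omega$. We shall often use Kato's inequality:
for $w\in\cS$,
\begin{equation}\label{kato}
  \zeta w=\cA^*w+f\qquad\hbox{implies}\qquad
  (\Re\zeta)|w|\le\cA^*|w|+|f|
\end{equation}
in the sense of distributions. Since $K$ is odd,
$\int x(\cB(f,g)+\cB(g,f))\d x=0$. Hence the first moments of $\Omega$
vanish, and so do those of any eigenfunction of $\cL$ with
$\Re\zeta>-\epsilon$.

\subsection{General properties}

\begin{proposition}\label{general}
i) Every Burgers vortex satisfies $\|\Omega\|_{L^1}=|\alpha|$. Those with
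parameters in a compact subset of $[0,1)\times\real$ form a compact subset
of $\cS$.\\[1mm]
ii) The vortex $\Omega$ is stable if and only if $\cL$ has no eigenvalue
with $\Re\zeta\ge0$. For any $\mu<\nu(\Omega)$ we have
$\|e^{t\cL}\|\le Ce^{-\mu t}$ on $L^2_0(m)$.\\[1mm]
iii) Stability is an open condition on the set of all triples
$(\lambda,\alpha,\Omega)$, where $\Omega$ is a Burgers vortex with
parameters $(\lambda,\alpha)$.
\end{proposition}

\proof i) By \eqref{kato}, $\cA^*|\Omega|$ is a nonnegative measure. Its
total mass is zero, so $\cA^*|\Omega|=0$. By the strong maximum principle,
$\Omega$ vanishes identically or nowhere, whence $\|\Omega\|_{L^1}=|\alpha|$.
Multiplying the equation by $\Omega$ gives
\begin{equation}\label{enstrophy}
  \|\nabla\Omega\|_{L^2}^2=\tfrac12\|\Omega\|_{L^2}^2~.
\end{equation}
Nash's inequality then yields $\|\Omega\|_{H^1}\le C|\alpha|$, and so
$\|U\|_{L^\infty}\le C|\alpha|$. Therefore
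$\cA\jx^k\le-\frac12k\epsilon\jx^k+C_k$ for all $k>0$, with $C_k$ locally
uniform in $(\lambda,\alpha)$. Integrating this against $|\Omega|$ bounds
all moments of $|\Omega|$. Since $|V|\le C\jx$, interior elliptic estimates
on the balls $B(x,\jx^{-1})$ now bound all seminorms of $\Omega$ in $\cS$.

ii) By Duhamel's formula and Lemma~\ref{compact}, $e^{t\cL}-e^{tL}$ is
compact on $L^2_0(m)$. By \eqref{semi2D}, the essential growth bound of
$e^{t\cL}$ is thus at most $-\epsilon$. Consequently, for each
$\mu<\epsilon$, the spectrum in $\{\Re\zeta\ge-\mu\}$ consists of finitely
many points with eigenvectors in $L^2_0(m)$, and if there are none then
$\|e^{t\cL}\|\le Ce^{-\mu t}$ \cite[Corollary~IV.2.11]{EN}. An eigenvector
with $\Re\zeta>-\epsilon$ satisfies
\begin{equation}\label{laplace}
  w=-\int_0^\infty e^{-\zeta t}e^{tL}
  \bigl(\cB(\Omega,w)+\cB(w,\Omega)\bigr)\d t~.
\end{equation}
Each application of \eqref{semi2D} and \eqref{bilin} to this formula
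increases the weight exponent by $1/8$, so $w\in L^2(m')$ for all $m'$.
Parabolic smoothing applied to $w=e^{-\zeta}e^{\cL}w$ then gives $w\in\cS$.

iii) If $\Re\zeta\ge0$ and $\|w\|_{L^2(m)}=1$, the bounds on $w$ in $\cS$
just obtained are independent of $\zeta$ and locally uniform in
$(\lambda,\alpha)$. Hence $\zeta w=\cL w$ is bounded, and so is $\zeta$.
Along a convergent sequence of vortices which are not stable, we can
therefore pass to the limit in the eigenvalue equation. \QED

The function $\alpha G_\lambda+w$, with $w\in L^2_0(m)$, is a Burgers vortex
if and only if $w$ is a fixed point of
\begin{equation}\label{Fdef}
  \cF(w)=-\int_0^\infty e^{tL}
  \cB(\alpha G_\lambda+w,\alpha G_\lambda+w)\d t~.
\end{equation}
Indeed, fixed points belong to $\cS$ by the argument used for
\eqref{laplace}. The map $\cF$ is continuous in $(\lambda,\alpha,w)$, and it
is compact by Lemma~\ref{compact}. An isolated Burgers vortex therefore has
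a Leray-Schauder index.

\begin{lemma}\label{degree}
i) If $\cL$ has no real eigenvalue $\zeta\ge0$, then $\Omega$ is isolated
and has index $1$.\\[1mm]
ii) For all $(\lambda,\alpha)$, the degree of $1-\cF$ on large balls is
$1$.\\[1mm]
iii) Given a continuous path $(\lambda_s,\alpha_s)$, $s\in[0,1]$, let
$Z\subset[0,1]\times\cS$ be the set of pairs $(s,\Omega)$ such that $\Omega$
is a Burgers vortex with parameters $(\lambda_s,\alpha_s)$. If $\cC$ is open
and closed in $Z$ and consists of stable vortices, then the number of points
of $\cC$ above $s$ is finite and independent of $s$.
\end{lemma}

\proof The right-hand side of \eqref{laplace} defines a compact operator
which depends continuously on $\zeta\ge0$. It equals $D\cF$ for $\zeta=0$,
and its norm tends to zero as $\zeta\to+\infty$. Under the assumption in i)
it never has the eigenvalue $1$, and i) follows. If $\alpha=0$, the only
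Burgers vortex is $\Omega=0$, and it is stable. So ii) follows from
Proposition~\ref{general}~i) and homotopy invariance. In iii), the set $Z$
is compact, so the topologies of $\cS$ and $L^2(m)$ agree on it. The total
index of $\cC$ above $s$ is then independent of $s$, and by i) it is the
number of points. \QED

\subsection{Flat vortices}

Here we assume that $\epsilon\le1/4$, and all constants are absolute. Let
$\hat f(x_1,\xi)$ be the Fourier transform of $f$ with respect to $x_2$.
Define
\[
  |h|_1=\int_\real\langle x_1\rangle|h(x_1)|\d x_1~,\qquad
  \|f\|_\flat=\int_\real|\hat f(\cdot,\xi)|_1\d\xi~.
\]
Then $\sup_{x_2}\int|f|\d x_1\le\|f\|_\flat$ and
$\|G_\lambda\|_\flat\le C\sqrt\epsilon$. The gap of $L$ is only $\epsilon$,
but the next estimate is uniform in $\epsilon$. The reason is that the
nonlinearity, once integrated over $x_1$, is a second derivative in $x_2$.

\begin{lemma}\label{flatlem}
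There exists $C_1>0$ such that, for all $f,g\in\cS$,
\[
  \int_0^\infty e^{\epsilon t}\bigl\|e^{tL}\bigl(\cB(f,g)+\cB(g,f)\bigr)
  \bigr\|_\flat\d t\le C_1\|f\|_\flat\|g\|_\flat~.
\]
\end{lemma}

\proof If $v=K*f$, then
\[
  \hat v(x_1,\xi)=\frac12\int_\real
  \begin{pmatrix}i\,{\rm sgn}\,\xi\\ {\rm sgn}(x_1-y_1)\end{pmatrix}
  e^{-|\xi||x_1-y_1|}\hat f(y_1,\xi)\d y_1~.
\]
Hence $F=(K*f)g+(K*g)f$ satisfies $\|F\|_\flat\le C\|f\|_\flat\|g\|_\flat$.
For $j(x_2)=\int F_2\d x_1$, the same formula gives
\[
  \hat\jmath(\xi)=\frac1{4\pi}\iiint{\rm sgn}(x_1{-}y_1)
  \Bigl(e^{-|\eta||x_1-y_1|}-e^{-|\xi-\eta||x_1-y_1|}\Bigr)
  \hat f(y_1,\eta)\hat g(x_1,\xi{-}\eta)\d x_1\d y_1\d\eta~.
\]
The difference of exponentials is bounded by
$|\xi||x_1-y_1|\le|\xi|\langle x_1\rangle\langle y_1\rangle$. Thus
\begin{equation}\label{flux}
  \int_\real\frac{|\hat\jmath(\xi)|}{|\xi|}\d\xi\le
  C\|f\|_\flat\|g\|_\flat~.
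\end{equation}

Let $L_1h=\partial_1^2h+a\partial_1(x_1h)$ and
$\tau=(e^{2\epsilon t}-1)/(2\epsilon)\ge t$. The semigroup in the variable
$x_2$ acts by
$\hat f(\xi)\mapsto e^{-\tau e^{-2\epsilon t}\xi^2}\hat f(e^{-\epsilon t}\xi)$,
so that
\begin{equation}\label{flatsemi}
  \|e^{tL}f\|_\flat=e^{\epsilon t}\int_\real e^{-\tau\xi^2}
  |e^{tL_1}\hat f(\cdot,\xi)|_1\d\xi~.
\end{equation}
The kernel $p_t(x_1,y_1)$ of $e^{tL_1}$ is the Gaussian in $x_1$ with mean
$e^{-at}y_1$ and variance $(1-e^{-2at})/a$. It satisfies
$|p_t(\cdot,y_1)|_1\le C\langle e^{-at}y_1\rangle$ and
$|\partial_{y_1}p_t(\cdot,y_1)|_1\le
Ce^{-at}(1+t^{-1/2})\langle e^{-at}y_1\rangle$. In particular
$|p_t(\cdot,y_1)-p_t(\cdot,0)|_1\le Ce^{-at}|y_1|$ for $t\ge1$. Therefore
\[
  |e^{tL_1}\partial_1h|_1\le Ce^{-at}(1+t^{-1/2})|h|_1~,\qquad
  |e^{tL_1}h|_1\le Ce^{-at}|h|_1\quad\hbox{if }\int h\d x_1=0~.
\]

Let $\Gamma(x_1)$ be the Gaussian of mass one with $L_1\Gamma=0$. We split
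$\div F$ into $\partial_1F_1+\partial_2(F_2-\Gamma j)$ and $\Gamma j'$.
Since $F_2-\Gamma j$ has zero mean in $x_1$ and
$|\xi|e^{-\tau\xi^2}\le t^{-1/2}$, we find
\[
  e^{\epsilon t}\bigl\|e^{tL}\bigl(\partial_1F_1+\partial_2(F_2-\Gamma j)
  \bigr)\bigr\|_\flat\le Ce^{(2\epsilon-a)t}(1+t^{-1/2})\|F\|_\flat~.
\]
This is integrable in time because $a-2\epsilon\ge1/4$. For the second part,
\eqref{flatsemi} and ${\rm d}\tau=e^{2\epsilon t}\d t$ give
\[
  \int_0^\infty e^{\epsilon t}\|e^{tL}(\Gamma j')\|_\flat\d t
  =|\Gamma|_1\int_\real\int_0^\infty e^{-\tau\xi^2}|\xi||\hat\jmath(\xi)|
  \d\tau\d\xi=|\Gamma|_1\int_\real\frac{|\hat\jmath(\xi)|}{|\xi|}\d\xi~,
\]
and we conclude by \eqref{flux}. \QED

\noindent{\bf Proof of Theorem~\ref{thmexist}~ii):} Choose $c_*$ so that
$\|\alpha G_\lambda\|_\flat\le1/(8C_1)$ when
$\alpha\le c_*\epsilon^{-1/2}$. Let $\Omega$ be a Burgers vortex with
$\|\Omega\|_\flat\le1/(2C_1)$. By \eqref{Fdef} and Lemma~\ref{flatlem},
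$\|\Omega\|_\flat\le\|\alpha G_\lambda\|_\flat+\frac14\|\Omega\|_\flat$.
Hence
\[
  \|\Omega\|_\flat\le\tfrac43\|\alpha G_\lambda\|_\flat\le1/(6C_1)~.
\]
If $w$ is an eigenfunction with $\Re\zeta>-\epsilon$, then \eqref{laplace}
gives $\|w\|_\flat\le\frac12\|w\|_\flat$, which is absurd. So
$\nu(\Omega)=\epsilon$. Along the path $(\lambda,s\alpha)$, the condition
$\|\Omega\|_\flat\le1/(2C_1)$ thus defines an open and closed set of stable
vortices. It has one point above $s=0$, hence one point $\Omega^\flat$ above
$s=1$ by Lemma~\ref{degree}. \QED

\subsection{Round vortices}

Let $u^G=K*G=\varpi(r)x^\perp$, where
$\varpi(r)=(1-e^{-r^2/4})/(2\pi r^2)$. Given $N\ge1$, we study the Burgers
vortices such that
\begin{equation}\label{hyp}
  y:=U-\alpha u^G\qquad\hbox{satisfies}\qquad |y(x)|\le N\jx^{-2}~.
\end{equation}
We shall show that they are stable and, if $N$ is suitably chosen, that they
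satisfy \eqref{hyp} with $N/2$ in place of $N$. In this subsection the
constants may depend on $N$, unless they are called absolute, but they never
depend on $\lambda$ or $\alpha$. We assume that
\begin{equation}\label{large}
  \alpha\ge C_2\log(1/\epsilon)~,
\end{equation}
where $C_2$ is large, depending on $N$. As $\epsilon\le1/2$, this implies
that $\alpha$ is large.

Our weights are built from the polynomial
\[
  S(x)=\frac{r^2}4\Bigl(1+\frac{2\pi\lambda}\alpha x_1x_2\Bigr)~,
\]
whose level sets approximate the streamlines. We have
$V=\alpha\varpi x^\perp+y-Ax$,
$x^\perp\cdot\nabla(x_1x_2)=x_1^2-x_2^2$ and
$2Ax\cdot x=r^2+\lambda(x_1^2-x_2^2)$. For $r^2\le\alpha$ it follows that
\[
  V\cdot\nabla S=-\frac{r^2}4+q+\cO\Bigl(\frac{\jx^4}\alpha\Bigr)~,\qquad
  q=\frac{x\cdot y}2-\frac\lambda4e^{-r^2/4}(x_1^2-x_2^2)~.
\]
The function $q$ is bounded. Since $\div y=0$, it has zero mean on every
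circle centered at the origin. For $0<\theta\le1$ and $r^2\le\alpha$ we
deduce
\begin{equation}\label{AeS}
  \cA e^{\theta S}=\theta e^{\theta S}\Bigl(1-(1-\theta)\frac{r^2}4+q
  +\cO\Bigl(\frac{\jx^4}\alpha\Bigr)\Bigr)~.
\end{equation}

We first estimate the tails, allowing losses which are polynomial in
$\alpha$. For a small constant $\kappa>0$, fixed in the next proof, let
\[
  E(x)=\min\bigl(e^{r^2/4},\,e^{\kappa\alpha}\jx^{1000}\bigr)~.
\]
Note that $E$ increases with $r$ and that $E\ge c\jx^{1000}$. We set
$\beta=\epsilon$ if $\epsilon\kappa\alpha\ge4000$, and $\beta=0$ otherwise.

\begin{lemma}\label{tails}
Under assumptions \eqref{hyp} and \eqref{large},
\begin{equation}\label{tail1}
  |\Omega|+|\nabla\Omega|\le C\alpha^4E^{-0.88}~.
\end{equation}
Moreover, any eigenfunction $w$ of $\cL$ with $\Re\zeta\ge-\beta$ satisfies
\begin{equation}\label{tail2}
  |w|\le C\alpha^6E^{-2/3}\|w\|_{L^1\cap L^4}~.
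\end{equation}
\end{lemma}

\proof Let $\theta\in\{0.7,0.9\}$, $\delta=0.01$ and $n=1000\,\theta$. We
construct a positive, locally Lipschitz function $\Phi$ such that, in the
sense of distributions,
\begin{equation}\label{lyap}
  \Phi\le CE^{\theta+\delta}~,\qquad
  (\cA+\beta)\Phi\le-E^{\theta-\delta}+C\,{\bf 1}_{r\le R_0}~,
\end{equation}
where $R_0$ is a constant. Choose $\kappa$ so small that, for
$r^2\le8\kappa\alpha$, we have $|S-r^2/4|\le\delta r^2/4$ and the remainder
in \eqref{AeS} is at most $1+r^2/100$. If $R_0$ is large, then
\[
  (\cA+\beta)e^{\theta S}\le-e^{\theta S}\le-E^{\theta-\delta}
  \qquad\hbox{for }R_0^2\le r^2\le8\kappa\alpha~,
\]
while $(\cA+\beta)e^{\theta S}\le C$ for $r\le R_0$.

Next consider the region $r^2\ge\kappa\alpha$. If $\psi$ is radial and
increasing, then \eqref{hyp} gives
$\cA\psi\le\Delta\psi+(Nr^{-2}-\epsilon r)\psi'$. In particular
\[
  \cA(\log r-r^{-1/2})\le-\tfrac14r^{-5/2}+2Nr^{-3}-\epsilon\le-\epsilon~,
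\]
\[
  \cA r^n\le2n^2r^{n-2}-n\epsilon r^n
  \le-\tfrac12n\epsilon r^n+C_3\epsilon^{1-n/2}~,
\]
where $C_3\ge1$, and the last term can be omitted if $\epsilon r^2\ge4n$. We
take $\psi=r^n$ if $\beta=\epsilon$, and
$\psi=\log r-r^{-1/2}+C_3^{-1}\epsilon^{n/2}r^n$ if $\beta=0$. In both cases
$1\le\psi\le Cr^n$ and $(\cA+\beta)\psi\le-c\,\epsilon^{1+n/2}r^n$. By
\eqref{large}, the factor $e^{\delta\kappa\alpha}$ compensates for this
power of $\epsilon$, so that
\[
  (\cA+\beta)(e^{\theta\kappa\alpha}\psi)\le
  -e^{(\theta-\delta)\kappa\alpha}\jx^n\le-E^{\theta-\delta}
  \qquad\hbox{for }r^2\ge\kappa\alpha~.
\]
Now $e^{\theta S}<e^{\theta\kappa\alpha}\psi$ for $r^2=\kappa\alpha$, and the
opposite inequality holds for $r^2=8\kappa\alpha$. Define
$\Phi=e^{\theta S}$ inside the first circle,
$\Phi=e^{\theta\kappa\alpha}\psi$ outside the second one, and let $\Phi$ be
the minimum of both functions in between. A minimum of supersolutions is a
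supersolution, so \eqref{lyap} holds.

If $\zeta w=\cA^*w+f$ with $\Re\zeta\ge-\beta$, testing \eqref{kato} against
$\Phi$ gives
\begin{equation}\label{L1tail}
  \int|w|E^{\theta-\delta}\d x\le C\|w\|_{L^1}
  +C\int|f|E^{\theta+\delta}\d x~.
\end{equation}
On the ball $B$ with center $x$ and radius $\ell=(\alpha+r)^{-1}$, we have
$|V|\le C/\ell$, and $E$ varies by a bounded factor. The local maximum
principle for subsolutions \cite[Section~8.6]{GT}, applied to \eqref{kato},
yields
\begin{equation}\label{localmax}
  |w(x)|\le C\ell^{-2}\int_B|w|\d x+C\ell^2\sup_B|f|~.
\end{equation}
For $w=\Omega$ we have $\zeta=0$ and $f=0$, and the interior gradient
estimate gives in addition
$|\nabla\Omega(x)|\le C\ell^{-3}\int_B|\Omega|\d x$. Together with
\eqref{L1tail} for $\theta=0.9$, this proves \eqref{tail1}. For an
eigenfunction we have $f=-(K*w)\cdot\nabla\Omega$, hence
$|f|\le C\alpha^4E^{-0.88}\|w\|_{L^1\cap L^4}$. Then \eqref{L1tail} for
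$\theta=0.7$ and \eqref{localmax} prove \eqref{tail2}. \QED

In the core of the vortex we need an estimate with no loss in $\alpha$. Let
$Y=L^2(\real^2,G^{-1}\d x)$ and $L_0=\Delta+\frac12x\cdot\nabla+1$. The
operator $-L_0$ on $Y$ is conjugate to the harmonic oscillator. Its
eigenvalues are $0,\frac12,1,\dots$, and the first two eigenspaces are
spanned by $G$ and by $\partial_1G,\partial_2G$. For $h=G^{-1/2}z$ we have
\[
  \|\nabla z\|_Y^2=\|z\|_Y^2-\langle L_0z,z\rangle_Y
  =\|\nabla h\|_{L^2}^2+\tfrac1{16}\|rh\|_{L^2}^2+\tfrac12\|h\|_{L^2}^2~.
\]
Thus the set $\{\|\nabla z\|_Y\le1\}$ is compact in $Y$ and in
$L^1\cap L^4$, and
\begin{equation}\label{embed}
  \|\jx^2z\|_{L^1\cap L^4}\le C\|\nabla z\|_Y~.
\end{equation}
If the mean and the first moments of $z$ vanish, then
$2\|z\|_Y^2\le\|\nabla z\|_Y^2$.

Let $R=\alpha^{1/10}$. Let $\chi$ be a radial cut-off function with
uniformly bounded derivatives, equal to $1$ for $r\le R$ and to $0$ for
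$r\ge R+1$. We write $\cO(\alpha^{-\infty})$ for a quantity which is
$\cO(\alpha^{-k})$ for all $k$. Since $E=e^{r^2/4}$ for $r\le R+1$, the bound
$|w|\le\alpha^7E^{-2/3}$ for $r\ge R$ implies
\begin{equation}\label{negligible}
  \|\jx^2(1-\chi)w\|_{L^1\cap L^4}+\|{\bf 1}_{R\le r\le R+1}\,w\|_Y
  =\cO(\alpha^{-\infty})~.
\end{equation}

\begin{proposition}\label{core}
Assume \eqref{hyp} and \eqref{large}. Let $w\in\cS$ have zero mean and zero
first moments, and let $v=K*w$. Suppose that
\begin{equation}\label{lineq}
  \zeta w=\cA^*w-v\cdot\nabla(\alpha G+W)+g~,
\end{equation}
where $\Re\zeta\ge-1/2$ and $\|\chi\nabla W\|_Y\le N$, and that
\begin{equation}\label{tailcond}
  |w|\le\alpha^7E^{-2/3}\|\nabla(\chi w)\|_Y\qquad\hbox{for }r\ge R~.
\end{equation}
Then $\|\nabla(\chi w)\|_Y\le4\|\chi g\|_Y$.
\end{proposition}

\proof If the claim fails for all choices of $C_2$, there is a sequence of
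counterexamples with $\alpha\to\infty$. We omit the index of the sequence.
We set $z=\chi w$, and we normalize so that $\|\nabla z\|_Y=1$ and
$\|\chi g\|_Y\le1/4$. Then \eqref{negligible} holds. Along a subsequence,
$z\to z_*$ in $Y$ and in $L^1\cap L^4$, and $v\to v_*=K*z_*$ uniformly. The
mean and the first moments of $z_*$ vanish, so $\|z_*\|_Y^2\le1/2$.

{\em Step 1: the energy identity.} Let $J=4\pi e^S$. On the support of
$\chi$,
\begin{equation}\label{Jexp}
  JG=1+\frac{\pi\lambda}{2\alpha}r^2x_1x_2
  +\cO\Bigl(\frac{r^8}{\alpha^2}\Bigr)=1+o(1)~.
\end{equation}
We multiply \eqref{lineq} by $\chi\bar zJ$, integrate, and take the real
part. After one integration by parts, the terms which contain derivatives of
$\chi$ are bounded by $C\alpha\|{\bf 1}_{R\le r\le R+1}w\|_Y^2=o(1)$.
Using $\div V=-1$ and \eqref{AeS} with $\theta=1$, we find
\[
  \Re\int(\cA^*z)\bar zJ=-\int|\nabla z|^2J+\frac12\int|z|^2(\cA J+J)
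  =-1+\|z\|_Y^2+\frac12\int\frac{|z|^2q}G+o(1)~.
\]
By \eqref{Jexp} and $\nabla G=-xG/2$,
\[
  -\alpha\int\chi\bar zJ\,v\cdot\nabla G
  =\frac\alpha2\int\chi\bar z\,x\cdot v
  +\frac{\pi\lambda}4\int\chi\bar z\,r^2x_1x_2\,x\cdot v+o(1)~.
\]
In the first integral on the right we may replace $\chi\bar z$ by $\bar z$
and $v$ by $K*z$, with an error $\cO(\alpha^{-\infty})$. The resulting
integral is purely imaginary, because the kernel $x\cdot K(x-x')$ is
antisymmetric in $(x,x')$. This is the cancellation found in \cite{GW05}. We
arrive at
\begin{equation}\label{energy}
  1+\Re\zeta\int|z|^2J=\|z\|_Y^2+\Re\langle\chi g,z\rangle_Y+\Re I+o(1)~,
\end{equation}
where
\[
  I=\frac12\int\frac{|z|^2q}G
  +\frac{\pi\lambda}4\int\chi\bar z\,r^2x_1x_2\,x\cdot v
  -\int\frac{\chi\bar z\,v\cdot\nabla W}G=\cO(1)~.
\]

{\em Step 2: the limit $z_*$ is radial.} We may assume that $z_*\ne0$. Then
$\Re\zeta$ is bounded by \eqref{energy}. Let
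\begin{equation}\label{Lamdef}
  \Lambda w=u^G\cdot\nabla w+(K*w)\cdot\nabla G~.
\end{equation}
Dividing \eqref{lineq} by $\alpha$ gives
\[
  \frac\zeta\alpha w+\Lambda w=\frac1\alpha
  \bigl(Lw-y\cdot\nabla w-v\cdot\nabla W+g\bigr)~,
\]
and the right-hand side tends to zero in the sense of distributions. Hence
$\zeta/\alpha$ converges to a purely imaginary number, and $z_*$ is an
eigenfunction of $\Lambda$. Since its first moments vanish, $z_*$ is radial
by Lemma~\ref{Lamlem}.

{\em Step 3: conclusion.} In $I$ we may replace $z,v$ by $z_*,v_*$, with an
error $o(1)$. As $z_*$ is radial, $v_*$ is a radial function times
$x^\perp$. All three integrals then vanish: the first because $q$ has zero
mean on circles, the second because $x\cdot v_*=0$, and the third because
$x^\perp\cdot\nabla W$ has zero mean on circles. So $I\to0$, and
\eqref{energy} gives
\[
  1\le\tfrac32\|z_*\|_Y^2+\tfrac14\|z_*\|_Y
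  \le\tfrac34+\tfrac1{4\sqrt2}<1~,
\]
a contradiction. \QED

\noindent{\bf Proof of Theorem~\ref{thmexist}~i):} Write $L=L_0+\lambda\cM$
with $\cM=\frac12(x_1\partial_1-x_2\partial_2)$. We use the corrector of
Moffatt, Kida and Ohkitani \cite{MKO}. By \cite[Proposition~3.1]{GW07} and
its proof, there is $w_\infty\in\cS$, equal to a radial function times
$x_1x_2$, such that $\Lambda w_\infty=\cM G$. This function and its
derivatives are bounded by polynomials times $G$.

Let $\Omega$ satisfy \eqref{hyp}, and put
$w=\Omega-\alpha G-\lambda w_\infty$. The mean and the first moments of $w$
vanish. The equation $\cA^*\Omega=0$ is equivalent to \eqref{lineq} with
\[
  \zeta=0~,\qquad W=\lambda w_\infty~,\qquad
  g=\lambda Lw_\infty-\lambda^2(K*w_\infty)\cdot\nabla w_\infty~.
\]
We take $N\ge\|\nabla w_\infty\|_Y$. By \eqref{tail1} we have
$|w|\le\alpha^7E^{-2/3}$. So \eqref{negligible} holds, and \eqref{tailcond}
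holds unless $\|\nabla(\chi w)\|_Y\le1$. Proposition~\ref{core} gives
$\|\nabla(\chi w)\|_Y\le\max(1,4\|g\|_Y)$. By \eqref{embed} and
\eqref{negligible}, the function $f=\Omega-\alpha G$ therefore satisfies
\begin{equation}\label{fbound}
  \|\chi\nabla f\|_Y+\|\jx^2f\|_{L^1\cap L^4}\le N_0~,
\end{equation}
where $N_0$ is an {\em absolute} constant. Since $f$ has zero mean and
$|K(x-x')-K(x)|=|x'|/(2\pi|x||x-x'|)$, the field $y=K*f$ satisfies
\[
  2\pi|x|^2|y(x)|\le\int|x'||f(x')|\d x'
  +\int\frac{|x'|^2|f(x')|}{|x-x'|}\d x'~.
\]
Hence $\jx^2|y|\le N_1$ for an absolute constant $N_1$. We now fix
$N=\max(1,\|\nabla w_\infty\|_Y,N_0,2N_1)$, and this fixes $\kappa$ and
$C_2$. Then \eqref{hyp} implies the same bound with $N/2$.

Next let $w$ be an eigenfunction of $\cL$ with $\Re\zeta\ge0$, or with
$\Re\zeta>-\epsilon$ in the case $\beta=\epsilon$. Its first moments vanish,
and it solves \eqref{lineq} with $W=f$ and $g=0$. By \eqref{tail2},
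\eqref{embed} and \eqref{negligible},
\[
  \|w\|_{L^1\cap L^4}\le C\|\nabla(\chi w)\|_Y
  +\cO(\alpha^{-\infty})\|w\|_{L^1\cap L^4}~.
\]
The last term can be absorbed, and then \eqref{tail2} implies
\eqref{tailcond}. Proposition~\ref{core} gives $\nabla(\chi w)=0$, hence
$w=0$. Thus $\Omega$ is stable, and $\nu(\Omega)=\epsilon$ if
$\beta=\epsilon$.

Condition \eqref{large} holds along the whole path $(s\lambda,\alpha)$, and
\eqref{hyp} defines an open and closed set of stable vortices over this
path. For $\lambda=0$, every integrable solution of \eqref{2DV} with
circulation $\alpha$ converges to $\alpha G$ \cite{GW05}. So $\alpha G$ is
the only Burgers vortex above $s=0$, and it satisfies \eqref{hyp}.
Lemma~\ref{degree} provides $\Omega^\circ$, and \eqref{fbound} gives the
bound in $L^1$. \QED

\subsection{Coexistence of vortices}

Choose $\lambda_*\in[1/2,1)$ so close to one that the range \eqref{window}
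is nonempty for all $\lambda\in[\lambda_*,1)$.

\medskip
\noindent{\bf Proof of Theorem~\ref{thmexist}~iii):} Parts i) and ii) cover
all $\alpha$ if $\lambda\ge\lambda_*$. Part i) covers all
$\lambda\le\lambda_*$ if $|\alpha|\ge\alpha_1$, for some $\alpha_1>0$. If
$\alpha=0$ or $\lambda=0$, the only Burgers vortex is $\alpha G_\lambda$,
and its gap is $\epsilon$; for $\lambda=0$ this is proved in \cite{GW05}. By
Proposition~\ref{general}~i) and iii), all Burgers vortices with parameters
in a neighborhood of these two axes are stable. At least one exists by
Lemma~\ref{degree}~ii). We can thus take
$\cK=[\lambda_0,\lambda_*]\times\{\alpha_0\le|\alpha|\le\alpha_1\}$ with
$\lambda_0,\alpha_0>0$ small. \QED

\noindent{\bf Proof of Theorem~\ref{thmthree}:} The integral of $G$ over the
strip $|x_2|<1$ exceeds $1/2$. In the range \eqref{window}, the integral of
$|\Omega^\circ|$ over this strip is thus at least $|\alpha|/2-C_*$, while
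that of $|\Omega^\flat|$ is at most $2C_*|\alpha|\sqrt\epsilon$. So
$\Omega^\circ\ne\Omega^\flat$ if $\lambda_*$ is close enough to one. By
Lemma~\ref{degree}, both vortices are isolated and have index $1$, and the
remaining Burgers vortices form a compact set of total index $-1$. If this
set is infinite, it contains a vortex which is not isolated. If it is
finite, it contains a vortex of negative index. In both cases,
Lemma~\ref{degree}~i) shows that this vortex has a real eigenvalue
$\zeta\ge0$, and Lemma~\ref{index} shows that it is not asymptotically
stable. \QED

\begin{remark}\label{sharp}
No Burgers vortex is flat if $|\alpha|\ge C\epsilon^{-1/2}$ with $C$ large.
To see this, let
\[
  Q=\iint\frac{(x_1-x_1')^2-(x_2-x_2')^2}{|x-x'|^2}\,\Omega(x)\Omega(x')
  \d x\d x'~.
\]
Testing $\cA^*\Omega=0$ against the stream function of $\Omega$, against
$x_1x_2$, and against $r^2$, we obtain
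\[
  8\pi\|\Omega\|_{L^2}^2=\alpha^2+\lambda Q~,\qquad
  Q=4\pi\int x_1x_2\,\Omega\d x~,\qquad
  \int(Ax\cdot x)\,\Omega\d x=2\alpha~.
\]
As $\Omega$ has one sign, $|Q|\le4\pi|\alpha|/\sqrt{a\epsilon}$. Hence
$\|\Omega\|_{L^2}^2\ge\alpha^2/(16\pi)$ if $|\alpha|\ge C\epsilon^{-1/2}$.
Let $\sigma(x_2)=\int|\Omega|\d x_1$. The one-dimensional Nash inequality
and H\"older's inequality give
$\|\Omega\|_{L^2}^2\le C\|\sigma\|_{L^2}^{4/3}\|\partial_1\Omega\|_{L^2}^{2/3}$.
By \eqref{enstrophy},
$\|\Omega\|_{L^2}^2\le C\|\sigma\|_{L^2}^2\le C|\alpha|\sup\sigma$. Thus
$\sup\sigma\ge c|\alpha|$, with $c>0$ absolute.
\end{remark}

\section{Stability with respect to three-dimensional perturbations}
\label{stab}

We now prove Theorem~\ref{thm3D}. The strategy is that of Gallay and Maekawa
\cite{GM11}: derivatives in $x_3$ decay quickly, which reduces the linear
problem to a vectorial problem in the plane. The additional point is
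Lemma~\ref{horiz}, which shows that the horizontal part of that problem is
stable for every Burgers vortex. Constants may now depend on $\Omega$ and
$\lambda$.

Let $\XXX$ be the space of all $\oo=(\omega_\perp,\omega_3)\in X^2(m)^3$
such that $\int\omega_3\d x_\perp=0$ for all $x_3$. We denote its norm by
$\|\cdot\|$, and the velocity field of $\oo$ by $\uu=(u_\perp,u_3)$. With
$\UU=(U,0)$ and $L_3=\partial_3^2-x_3\partial_3$, the linearization of
\eqref{3DV} at $\Omega\ee_3$ is $\partial_t\oo=\LLL\oo+\PPP\oo$, where
\[
  \LLL\oo=\begin{pmatrix}(L+L_3-1-A)\omega_\perp\\(L+L_3)\omega_3
  \end{pmatrix}~,\qquad
  \PPP\oo=\nabla\times(\UU\times\oo+\uu\times\Omega\ee_3)~.
\]
Expanding the curl, we obtain $\LLL+\PPP=L_3+\DDD+\HHH$. Here
$\DDD\oo=(\cL_\perp\omega_\perp,\cL\omega_3)$ acts on the horizontal
variables only, with
\[
  \cL_\perp\omega_\perp=(L-1-A)\omega_\perp
  -\nabla^\perp(U_1\omega_2-U_2\omega_1)~,\qquad
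  \nabla^\perp=(-\partial_2,\partial_1)~.
\]
The remainder is
\begin{equation}\label{Hdef}
  \HHH\oo=\begin{pmatrix}U\partial_3\omega_3+\Omega\,\partial_3u_\perp\\
  -\div(\Omega\tilde u)\end{pmatrix}~,\qquad
  \tilde u=u_\perp-K*\omega_3~,
\end{equation}
where the convolution and the divergence are taken in $x_\perp$.

\begin{lemma}\label{horiz}
For any Burgers vortex, $\|e^{t\cL_\perp}\|\le Ce^{-t}$ on $L^2(m)^2$.
\end{lemma}

\proof The semigroup generated by $L-1-A$ is $\cO(e^{-(1+\epsilon)t})$. As
in Proposition~\ref{general}~ii), it is therefore enough to exclude
eigenfunctions $\omega_\perp\in\cS^2$ with $\Re\zeta\ge-1$. The function
$d=\div\omega_\perp$ has zero mean and satisfies $(\zeta+1)d=Ld$, so $d=0$
by \eqref{semi2D}. Thus $\omega_\perp=\nabla^\perp\phi$ for some
$\phi\in\cS$. Since
\[
  (L-1-A)\nabla^\perp\phi=\nabla^\perp(L-2)\phi~,\qquad
  U_1\omega_2-U_2\omega_1=U\cdot\nabla\phi~,
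\]
we find $(\zeta+2)\phi=\cA^*\phi$. Integrating \eqref{kato} gives
$(\Re\zeta+2)\|\phi\|_{L^1}\le0$, hence $\phi=0$. \QED

By \eqref{BS3},
$\|\UU\times\oo+\uu\times\Omega\ee_3\|_{X^2(m)}\le C\|\oo\|$. In view of
\eqref{semi3D}, the Volterra equation
\begin{equation}\label{volterra}
  \oo(t)=e^{t\LLL}\oo^0+\int_0^te^{(t-s)\LLL}\PPP\oo(s)\d s
\end{equation}
therefore defines a semigroup $T(t)$ on $\XXX$, with
$\|T(t)\|\le Ce^{C_4t}$ for some $C_4>0$.

\begin{proposition}\label{linear}
If $0<\mu<\nu(\Omega)$, then for all $t>0$
\[
  \|T(t)\oo^0\|\le Ce^{-\mu t}\|\oo^0\|~,\qquad
  \|T(t)\nabla\times\FF\|\le Ce^{-\mu t}(1+t^{-3/4})\|\FF\|_{X^{4/3}(m)}~.
\]
\end{proposition}

\proof The third component of a curl has zero horizontal mean. For $t\le1$,
the second estimate follows from \eqref{semi3D} and \eqref{volterra}. For
$t>1$ it then follows from the first one, which we now prove.

We have $\partial_3e^{t\LLL}=e^{-t}e^{t\LLL}\partial_3$, and $\PPP$ commutes
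with $\partial_3$. Differentiating \eqref{volterra}, we get
$\partial_3T(t)=e^{-t}T(t)\partial_3$, and also
$\|\partial_3T(t)\|\le Ct^{-1/2}$ for $t\le1$. Thus $\partial_3^kT(1)$,
which is a multiple of $(\partial_3T(1/k))^k$, is bounded for every $k$.
Consequently
\begin{equation}\label{highder}
  \|\partial_3^kT(t)\oo^0\|\le C_ke^{(C_4-k)t}\|\oo^0\|~,\qquad t\ge1~.
\end{equation}
We fix an integer $k\ge C_4+2$.

Next we estimate $\HHH$. The horizontal velocity of a vorticity field which
does not depend on $x_3$ is $K*\omega_3$. Hence $\tilde u(\cdot,x_3)$ is the
horizontal velocity, at height $x_3$, of the field
$x'\mapsto\oo(x'_\perp,x'_3)-\oo(x'_\perp,x_3)$. By \eqref{BS3}, for all
$h\ge1$,
\[
  \|\tilde u\|_{X^4(0)}\le C\int_\real\frac{\min(\|\oo\|,|s|\,
  \|\partial_3\oo\|)}{|s|^{3/2}}\d s
  \le Ch^{-1/2}\|\oo\|+Ch^{1/2}\|\partial_3\oo\|~.
\]
Moreover $\div\tilde u=-\partial_3u_3$ and
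$\|\partial_3\uu\|_{X^4(0)}\le C\|\partial_3\oo\|$. We insert these bounds
in \eqref{Hdef}, and we interpolate $\partial_3\oo$ between $\oo$ and
$\partial_3^k\oo$. This shows that $\HHH\oo\in\XXX$ and that, for every
$\eta>0$,
\begin{equation}\label{Hest}
  \|\HHH\oo\|\le\eta\|\oo\|+C_\eta\|\partial_3^k\oo\|~.
\end{equation}

Take $\mu<\mu_1<\nu(\Omega)$. The semigroup $T_0(t)$ associated with
$L_3+\DDD$ is given by \eqref{mehler} with $\DDD$ in place of $L$. By
Proposition~\ref{general}~ii) and Lemma~\ref{horiz}, it satisfies
$\|T_0(t)\|\le C_5e^{-\mu_1t}$ on $\XXX$. For $t\ge1$, the function
$\oo(t)=T(t)\oo^0$ solves
\[
  \oo(t)=T_0(t-1)\oo(1)+\int_1^tT_0(t-s)\HHH\oo(s)\d s~.
\]
By \eqref{highder} and \eqref{Hest},
\[
  e^{\mu_1t}\|\oo(t)\|\le C_\eta\|\oo^0\|
  +C_5\eta\int_1^te^{\mu_1s}\|\oo(s)\|\d s~.
\]
We choose $\eta=(\mu_1-\mu)/C_5$ and apply Gronwall's lemma. \QED

\noindent{\bf Proof of Theorem~\ref{thm3D}:} Test $\nabla\cdot\oo^0=0$
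against $\phi(x_3)\psi(x_\perp/h)$, where $\psi$ is a cut-off function, and
let $h\to\infty$. Since $L^2(m)\subset L^1$, this shows that $\alpha'$ does
not depend on $x_3$. Clearly $|\alpha'-\alpha|\le C\|\oo^0\|_{X^2(m)}$. The
map $\cF$ is polynomial in $(\alpha,w)$, and $1-D\cF$ is invertible at a
stable vortex. The implicit function theorem thus provides $\Omega'$. Let
$\UU'$ be its velocity field.

The difference $\oo=\OO-\Omega'\ee_3$ satisfies $\oo(0)\in\XXX$ and
$\|\oo(0)\|\le C\|\oo^0\|_{X^2(m)}$. Equation \eqref{3DV} becomes
\[
  \oo(t)=T(t)\oo(0)+\int_0^tT(t-s)\nabla\times\FF(s)\d s~,\qquad
  \FF=(\uu+\UU'-\UU)\times\oo+\uu\times(\Omega'-\Omega)\ee_3~.
\]
By \eqref{BS3} and H\"older's inequality,
$\|\FF\|_{X^{4/3}(m)}\le C(\|\oo\|+|\alpha'-\alpha|)\|\oo\|$, and the
corresponding Lipschitz bound holds. We apply Proposition~\ref{linear} with
a rate slightly larger than $\mu$. If $\delta$ is small, the right-hand side
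of the integral equation is then a contraction on a ball of radius
$C\|\oo^0\|_{X^2(m)}$ for the norm $\sup_{t\ge0}e^{\mu t}\|\oo(t)\|$. The
fixed point is divergence-free, because $e^{t\LLL}$ preserves this property
and the other terms in the equation are curls. This proves \eqref{conv}.
Uniqueness among all mild solutions follows from the same estimates on short
time intervals. \QED

\section{Appendix}\label{appendix}

\subsection{Estimates for the semigroups and the Biot-Savart law}

The following estimates are proved in \cite[Propositions~4.2, 4.6, 4.9]{GW06},
in the numbering of the arXiv version. For $m>3/2$, the semigroup $e^{tL}$
is strongly continuous and uniformly bounded on $L^2(m)$. For
$f\in L^2_0(m)$ and $1\le p\le2$,
\begin{equation}\label{semi2D}
\begin{split}
  \|e^{tL}f\|_{L^2(m)}&\le Ce^{-\epsilon t}\|f\|_{L^2(m)}~,\\
  \|e^{tL}\div F\|_{L^2(m)}&\le Ce^{-\epsilon t}(1+t^{-1/p})\|F\|_{L^p(m)}~.
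\end{split}
\end{equation}
The kernel of $e^{tL}$ is an explicit Gaussian. From it one sees that the
constants are locally uniform in $\lambda$, that $e^{tL}$ depends strongly
continuously on $\lambda$, and that $e^{tL}$ is smoothing for $t>0$.

In three dimensions,
\begin{equation}\label{mehler}
  (e^{t(L+L_3)}f)(\cdot,x_3)=\frac1{\sqrt{2\pi}}\int_\real e^{-s^2/2}\,
  e^{tL}f\bigl(\cdot,x_3e^{-t}+s\sqrt{1-e^{-2t}}\bigr)\d s~.
\end{equation}
The semigroup $e^{t\LLL}$ is uniformly bounded on $X^2(m)^3$, and for
$0<t\le1$ and $j=1,2,3$,
\begin{equation}\label{semi3D}
  \|e^{t\LLL}\partial_j\FF\|_{X^2(m)}\le Ct^{-1/p}\|\FF\|_{X^p(m)}~.
\end{equation}
It is continuous in time only for the topology of locally uniform
convergence in $x_3$. The time integrals in Section~\ref{stab} are taken in
that topology, as in \cite[Corollary~4.7 and Remark~4.8]{GW06}. Finally, the
proof of \cite[Proposition~4.9]{GW06} shows that the three-dimensional
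Biot-Savart law satisfies
\begin{equation}\label{BS3}
  \|\uu(\cdot,x_3)\|_{L^4}\le C\int_\real\min(|s|^{-1/2},|s|^{-3/2})\,
  \|\oo(\cdot,x_3+s)\|_{L^2(m)}\d s\le C\|\oo\|_{X^2(m)}~.
\end{equation}

In two dimensions we need a small gain of weight.

\begin{lemma}\label{compact}
For $m>3/2$,
\begin{equation}\label{bilin}
  \|(K*f)g\|_{L^{4/3}(m+1/8)}\le C\|f\|_{L^2(m)}\|g\|_{L^2(m)}~.
\end{equation}
If $f(t),g(t)$ stay in a given bounded subset of $L^2(m)$, and $\lambda$ in
a compact subset of $[0,1)$, then the integrals
$\int_0^\tau e^{tL}\cB(f(t),g(t))\d t$, $0<\tau\le\infty$, stay in a compact
subset of $L^2_0(m)$.
\end{lemma}

\proof We have
$\jx^{1/4}|K*f|\le C|x|^{-1}*(\jx^{1/4}|f|)+C|x|^{-3/4}*|f|$. By the
Hardy-Littlewood-Sobolev inequality, the $L^4$ norm of the right-hand side
is at most $C\|\jx^{1/4}f\|_{L^{4/3}}+C\|f\|_{L^{8/7}}\le C\|f\|_{L^2(m)}$.
Since $b\le\jx^2$, H\"older's inequality gives \eqref{bilin}. By
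\eqref{semi2D}, the contribution of $t<\eta$ to the integral is
$\cO(\eta^{1/4})$. The remaining part and its gradient are bounded in
$L^2(m+1/8)$, so this part stays in a compact subset of $L^2(m)$. \QED

\subsection{The eigenfunctions of $\Lambda$}

The kernel of the operator \eqref{Lamdef} was determined by Maekawa
\cite{Ma3}, and nonzero eigenvalues are excluded by a classical
critical-layer argument. We include a proof of both facts.

\begin{lemma}\label{Lamlem}
If $z,\nabla z\in Y$ and $\Lambda z=i\tau z$ with $\tau\in\real$, then $z$
is the sum of a radial function and a linear combination of $\partial_1G$
and $\partial_2G$.
\end{lemma}

\proof Let $z_n(r)e^{in\vartheta}$, $n\ne0$, be a Fourier mode of $z$ in
polar coordinates. Write $z_n=\Delta_n\phi$, where
$\Delta_n=\partial_r^2+r^{-1}\partial_r-n^2r^{-2}$ and $\phi$ vanishes at
$0$ and at infinity. The function $z_n$ is continuous for $r>0$, and with
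$c=\tau/n$ the equation reads
\[
  (\varpi-c)\Delta_n\phi+\tfrac12G\phi=0~.
\]
Note that $\varpi>0$ and $\varpi'<0$ for $r>0$.

Suppose that $c\le0$. The positive function $\phi_*=r\varpi$ solves the
equation with $n=1$ and $c=0$. Multiplying by $\bar\phi/(\varpi-c)$ and
integrating, we obtain
\[
  \int_0^\infty\Bigl(\phi_*^2\,|(\phi/\phi_*)'|^2+\frac{n^2-1}{r^2}|\phi|^2
  +\frac G2\Bigl(\frac1\varpi-\frac1{\varpi-c}\Bigr)|\phi|^2\Bigr)r\d r=0~.
\]
So either $\phi=0$, or $|n|=1$ and $\phi$ is a multiple of $\phi_*$. In the
latter case $z_n$ is a multiple of $G'(r)$.

If $c\ge\varpi(0)$, then $\bar\phi\Delta_n\phi\ge0$, and integration gives
$\phi=0$. If $c=\varpi(r_0)$ with $r_0>0$, then $\phi(r_0)=0$, and the same
argument on $(r_0,\infty)$ shows that $\phi=0$ there. Hence
$\phi(r_0)=\phi'(r_0)=0$. Near $r_0$ we have
$|\phi''|\le C|\phi'|+C|\phi|/|r-r_0|$, and the right-hand side is bounded
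by $C$ times the supremum of $|\phi'|$ between $r$ and $r_0$. It follows
that $\phi=0$ near $r_0$, and then everywhere. \QED

\subsection{The index of an asymptotically stable vortex}

Let $\Psi_t$ be the local semiflow of \eqref{2DV} in the affine space
$\alpha G_\lambda+L^2_0(m)$. An equilibrium is asymptotically stable if it
is Lyapunov stable and attracts all points of some neighborhood. For
ordinary differential equations the next statement is classical, see
\cite{KZ}.

\begin{lemma}\label{index}
An asymptotically stable Burgers vortex $\Omega_*$ is isolated and has index
$1$.
\end{lemma}

\proof Let $B\subset B_1$ be closed balls centered at $\Omega_*$, such that
all orbits starting in $B_1$ converge to $\Omega_*$ and all orbits starting
in $B$ stay in $B_1$. Then $B$ contains no periodic point other than
$\Omega_*$. In particular $\Omega_*$ is isolated.

We claim that $\Psi_t\to\Omega_*$ uniformly on $B$. Let $\Omega_n\in B$ and
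$t_n\to\infty$. By Duhamel's formula, \eqref{semi2D} and
Lemma~\ref{compact}, a subsequence of $\Psi_{t_n/2}\Omega_n$ converges to a
point of $B_1$. This point is attracted by $\Omega_*$. Continuity of the
semiflow and Lyapunov stability then give
$\Psi_{t_n}\Omega_n\to\Omega_*$ along the subsequence, which proves the
claim.

For $t>0$, let $s(\tau,t)\in[0,t)$ be the residue of $-\tau$ modulo $t$, and
let $s(\tau,0)=0$. For $\Omega\in B$ define
\[
  \cH_t(\Omega)=\alpha G_\lambda-\int_0^\infty e^{\tau L}
  \cB\bigl(\Psi_{s(\tau,t)}\Omega,\Psi_{s(\tau,t)}\Omega\bigr)\d\tau~.
\]
This map is continuous in $(t,\Omega)$ by dominated convergence, and its
range is relatively compact by Lemma~\ref{compact}. For $t=0$ it is the map
\eqref{Fdef}, up to the translation by $\alpha G_\lambda$. For $t>0$ we
split the integral into intervals of length $t$ and use Duhamel's formula.
This gives
\[
  \Omega-\cH_t(\Omega)=(1-e^{tL})^{-1}(\Omega-\Psi_t\Omega)~,
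\]
where the inverse is taken in $L^2_0(m)$. So $\cH_t$ has no fixed point on
$\partial B$, and $\cH_t\to\Omega_*$ uniformly on $B$ as $t\to\infty$. By
homotopy invariance, the index is $1$. \QED

\begin{thebibliography}{99}

\bibitem{BK}
K.~N. Beronov and S.~Kida.
Linear two-dimensional stability of a Burgers vortex layer.
{\em Phys. Fluids}, 8:1024--1035, 1996.

\bibitem{Bu}
J.~M. Burgers.
A mathematical model illustrating the theory of turbulence.
{\em Adv. Appl. Mech.}, 1:171--199, 1948.

\bibitem{EN}
K.-J. Engel and R.~Nagel.
{\em One-Parameter Semigroups for Linear Evolution Equations}.
Springer, 2000.

\bibitem{GM11}
Th. Gallay and Y.~Maekawa.
Three-dimensional stability of Burgers vortices.
{\em Comm. Math. Phys.}, 302:477--511, 2011.

\bibitem{GM16}
Th. Gallay and Y.~Maekawa.
Existence and stability of viscous vortices.
In {\em Handbook of Mathematical Analysis in Mechanics of Viscous Fluids}.
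Springer, 2018. arXiv:1610.08384.

\bibitem{GW05}
Th. Gallay and C.~E. Wayne.
Global stability of vortex solutions of the two-dimensional Navier-Stokes
equation.
{\em Comm. Math. Phys.}, 255:97--129, 2005.

\bibitem{GW06}
Th. Gallay and C.~E. Wayne.
Three-dimensional stability of Burgers vortices: the low Reynolds number
case.
{\em Phys. D}, 213:164--180, 2006. arXiv:math/0503354.

\bibitem{GW07}
Th. Gallay and C.~E. Wayne.
Existence and stability of asymmetric Burgers vortices.
{\em J. Math. Fluid Mech.}, 9:243--261, 2007.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger.
{\em Elliptic Partial Differential Equations of Second Order}.
Springer, second edition, 1983.

\bibitem{KZ}
M.~A. Krasnosel'skii and P.~P. Zabreiko.
{\em Geometrical Methods of Nonlinear Analysis}.
Springer, 1984.

\bibitem{Ma1}
Y.~Maekawa.
On the existence of Burgers vortices for high Reynolds numbers.
{\em J. Math. Anal. Appl.}, 349:181--200, 2009.

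\bibitem{Ma2}
Y.~Maekawa.
Existence of asymmetric Burgers vortices and their asymptotic behavior at
large circulations.
{\em Math. Models Methods Appl. Sci.}, 19:669--705, 2009.

\bibitem{Ma3}
Y.~Maekawa.
Spectral properties of the linearization at the Burgers vortex in the high
rotation limit.
{\em J. Math. Fluid Mech.}, 13:515--532, 2011.

\bibitem{MKO}
H.~K. Moffatt, S.~Kida, and K.~Ohkitani.
Stretched vortices---the sinews of turbulence; large-Reynolds-number
asymptotics.
{\em J. Fluid Mech.}, 259:241--264, 1994.

\bibitem{Neu}
J.~C. Neu.
The dynamics of stretched vortices.
{\em J. Fluid Mech.}, 143:253--276, 1984.

\bibitem{PP}
A.~Prochazka and D.~I. Pullin.
Structure and stability of non-symmetric Burgers vortices.
{\em J. Fluid Mech.}, 363:199--228, 1998.

\bibitem{RS}
A.~C. Robinson and P.~G. Saffman.
Stability and structure of stretched vortices.
{\em Stud. Appl. Math.}, 70:163--181, 1984.

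\end{thebibliography}

\end{document}
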